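\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\td}{\mathrm{d}}

\title{Metrics without conjugate points on graph manifolds via weighted curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Riemannian metric without conjugate points on every closed orientable graph manifold
whose decomposition matrix has a negative eigenvalue,
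and we show that there is no such metric when the matrix is positive-definite.
This determines which closed orientable three-manifolds carry metrics without conjugate points,
apart from one explicit borderline family.
Infinitely many of the manifolds obtained have no metric of nonpositive curvature.
The metrics have curvature of both signs, and conjugate points are excluded
by choosing along each geodesic a weight that makes a weighted curvature nonpositive.
\end{abstract}

\section{Introduction}

A complete Riemannian manifold has \emph{no conjugate points}
if any two points of its universal cover are joined by a unique geodesic.
The basic examples are manifolds of nonpositive sectional curvature.
There are metrics without conjugate points having some positive curvature \cite{Gu},
but the condition is nevertheless very restrictive.
For instance, such a metric on a torus is flat \cite{BI,Ho}.
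It is a long-standing question whether a closed manifold with a metric without conjugate points
must also carry a metric of nonpositive curvature (see \cite{BM,IK}).

The evidence for a positive answer came from fundamental groups.
Croke--Schroeder \cite{CS} proved, for analytic metrics, that solvable subgroups are virtually abelian.
Ivanov--Kapovitch \cite{IK} proved, for smooth metrics, that centralizers virtually split.
Together with geometrization and a theorem of Leeb \cite{Le},
their work settles the question for all closed three-manifolds except \emph{graph manifolds},
which are glued from Seifert fibred pieces along tori.
Leeb also found graph manifolds without nonpositively curved metrics,
and those having such metrics were determined by Buyalo, Kobel'skii and Svetlov (see \cite{BS}).
The problem left open by \cite{IK} is to determine the graph manifolds
that carry metrics without conjugate points.

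The aim of this article is to solve this problem outside one borderline family.
A graph manifold $M$ has a \emph{charge} $k_v$ for each piece
and an intersection number $b_w \neq 0$ for each gluing torus.
They define a symmetric matrix, whose least eigenvalue we denote by $\Lambda(M)$
(Definition~\ref{df:matrix}).
Our \emph{existence theorem} (Theorem~\ref{th:exist})
and \emph{obstruction theorem} (Theorem~\ref{th:obst}) give the following.
\begin{itemize}
\item If $\Lambda(M)<0$, then $M$ has a smooth metric without conjugate points.
\item If $\Lambda(M)>0$, or if $\Lambda(M)=0$ and charges of both signs occur,
then $M$ has no such metric.
\end{itemize}
We do not decide the case where $\Lambda(M)=0$ and all charges have the same sign
(see Remark~\ref{rm:border}).
Every other closed orientable three-manifold is covered by Corollary~\ref{cr:class}.

For example, let $M$ consist of two pieces glued along one torus.
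The first alternative is then $|k_1k_2|b^2<1$,
whereas nonpositive curvature requires $0<k_1k_2b^2<1$ or $k_1=k_2=0$ \cite{BS}.
In particular, the question above has a negative answer in every dimension $n \ge 3$
(Corollary~\ref{cr:all}).
We recall, without having been able to consult it, that a 2026 preprint of OpenAI announces
one three-manifold answering the question negatively.
We do not use that work, and we claim no priority for the existence of a single example.
The contribution here is the construction in the whole range $\Lambda(M)<0$,
together with the matching obstruction.

Our index estimate can be phrased in terms of weighted comparison geometry.
Lu--Minguzzi--Ohta \cite{LMO}, extending Wylie--Yeroshkin \cite{WY},
allow a weight $\psi$ depending on the direction of motion,
and use it both to rescale Jacobi fields and to reparametrize geodesics.
For one transversal direction and the parameter $\epsilon=0$ of their $\epsilon$-range,
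this replaces a curvature $K$ with
\begin{equation}\label{eq:Kpsi}
K_\psi:=K+\ddot\psi+\dot\psi^2.
\end{equation}
In \cite{LMO}, lower bounds of weighted curvature produce conjugate points.
Here an upper bound of the same expression excludes them.
Near each gluing torus we reduce the index form to one variable,
and we find a weight for which $K_\psi$ has the sign of an explicit polynomial in the metric
and its first two derivatives.
We then build a metric for which this sign is nonpositive.
The requirement that diverging families of geodesics still diverge after a passage through such a region
is the invariant cone method of \cite{Wo}, used for surfaces with rotationally symmetric caps in \cite{Do}.

This article is organized as follows.
Section~\ref{sc:graph} collects the topological notions.
In Section~\ref{sc:collar} we introduce the weighted curvature of a collar and construct the collars.
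The main theorems are proved in Section~\ref{sc:main}.

\section{Preliminaries for graph manifolds}\label{sc:graph}

We refer to \cite{AFW,Sc} for the basics of three-manifolds.
The cohomology classes and the matrix used below are taken from \cite{BS,Ne}.
We include the short proofs in order to fix signs and to allow non-orientable bases.

\subsection{Graph manifolds}

Let $\{M_v\}$ be a finite family of compact connected oriented Seifert fibred three-manifolds
with nonempty boundary, whose base orbifolds $B_v$ have negative Euler characteristic.
Denote the boundary tori by $T_w$, and the piece containing $T_w$ by $M_{v(w)}$.
Let $\iota$ be an orientation reversing involution of $\bigsqcup_w T_w$ without fixed points,
and write $T_{\bar w}:=\iota(T_w)$.
The case $\bar w=w$ is allowed and produces a Klein bottle.
Choose an orientation of the fibres on each $T_w$, let $f_w \in H_1(T_w;\Z)$ be their class, and put
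\[ f'_w:=\iota_*f_{\bar w}, \qquad b_w:=f_w \cdot f'_w. \]
Since $\iota$ reverses the orientation, we have $b_{\bar w}=b_w$.

\begin{definition}[Graph manifolds]
We call $M:=(\bigsqcup_v M_v)/\iota$ a \emph{graph manifold}
if it is connected and $b_w \ne 0$ for all $w$.
\end{definition}

The pieces and their boundary tori are $\pi_1$-injective.
By geometrization, a closed orientable aspherical three-manifold is a graph manifold in this sense,
or has a hyperbolic piece, or is modelled on
$\R^3$, $\HH^2 \times \R$, $\mathrm{Nil}$, $\mathrm{Sol}$ or $\widetilde{\mathrm{SL}}_2$.

Let $\cO_v$ be the real local system on $M_v$ given by the orientations of the fibres.
A class $l \in H^1(M_v;\cO_v)$ has a well-defined value $a(l)$ on a regular fibre.
For $v(w)=v$, the chosen orientation of $f_w$ turns the restriction of $l$ to $T_w$
into a linear form $l_w$ on $H_1(T_w;\R)$, with $l_w(f_w)=a(l)$.
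The number
\[ x_w(l):=l_w(f'_w)/b_w \]
does not depend on the orientations of the fibres.

The interior of $M_v$ has a finite volume $\HH^2 \times \R$-structure \cite{Sc}.
Thus $B_v$ has a hyperbolic metric $h_v$ with cusps,
and the $\R$-coordinate gives a closed $\cO_v$-valued $1$-form $\omega_v^0$.
We normalize it to have the value $1$ on a regular fibre.
Each cusp is a product $[0,\infty) \times T_w$, and $T_w$ has an affine structure
in which $\omega^0_v$ and $\td y$ have constant coefficients.
Here $y \in \R/\Z$ is the horocyclic coordinate on $B_v$.
The \emph{charge} of $M_v$ is
\[ k_v:=\sum_{v(w)=v} x_w([\omega_v^0]). \]

\begin{lemma}\label{lm:class}
\begin{enumerate}[{\rm (i)}]
\item Given $a \in \R$, the tuples $(x_w(l))_{v(w)=v}$ of the classes $l$ with $a(l)=a$
are exactly the tuples with sum $k_va$.
\item If $a(l)>0$, then $l$ is represented by a closed form $\omega$ with constant coefficients on the cusps,
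such that $h_v+\omega^2$ is locally isometric to $\HH^2 \times \R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes with $a(l)=a$ are those of $\omega=a\omega_v^0+\mu$,
where $\mu$ is pulled back from a closed twisted $1$-form on $B_v$.
We may take $\mu$ to be a constant multiple of $\td y$ on each cusp.
Since $\omega$ is closed and does not vanish on the fibres when $a>0$, we obtain (ii).

The orientation of $M_v$ identifies $\cO_v$ with the orientation system of $B_v$.
Up to a universal sign, $x_w([\mu])$ is the integral of $\mu$ over the corresponding boundary circle.
The exact sequence
\[ H^1(B_v;\cO_v) \to H^1(\partial B_v;\cO_v) \to H^2(B_v,\partial B_v;\cO_v) \cong \R \]
shows that the only restriction on these integrals is that their sum vanishes.
This gives (i).
\end{proof}

\subsection{Compatible classes}

\begin{definition}[Decomposition matrix]\label{df:matrix}
Define a symmetric matrix $A$, indexed by the pieces, by
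\[ (Aa)_v:=|k_v|a_v-\sum_{v(w)=v}\frac{a_{v(\bar w)}}{|b_w|}, \]
and let $\Lambda(M)$ be its least eigenvalue.
We say that $M$ is \emph{borderline} if $\Lambda(M)=0$ and all the charges have the same sign.
\end{definition}

\begin{definition}[Compatible classes]
Let $l^v \in H^1(M_v;\cO_v)$ be classes with $a_v:=a(l^v)>0$, and write $l_w:=(l^{v(w)})_w$.
They are said to be \emph{compatible} if
\begin{equation}\label{eq:comp}
|l_w(f'_w)| \le a_{v(\bar w)}
\end{equation}
for all $w$, with equality only when $l_w=\pm l_{\bar w} \circ \iota_*$.
They are \emph{strictly compatible} if equality never occurs.
\end{definition}

\begin{lemma}\label{lm:spec}
\begin{enumerate}[{\rm (i)}]
\item If $\Lambda(M)<0$, then there are strictly compatible classes.
\item If there are compatible classes, then $\Lambda(M)<0$ or $M$ is borderline.
\end{enumerate}
\end{lemma}

\begin{proof}
The off-diagonal entries of $A$ are nonpositive and $M$ is connected.
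By the Perron--Frobenius theorem, $\Lambda(M)$ has an eigenvector $a^0$ with positive entries.

(i) We have $|k_v|a^0_v<\sum_{v(w)=v} a^0_{v(\bar w)}/|b_w|$.
Hence $k_va_v^0$ is a sum of numbers $x_w$ with $|x_w|<a^0_{v(\bar w)}/|b_w|$,
and Lemma~\ref{lm:class}(i) provides the classes.

(ii) Put $x_w:=x_w(l^{v(w)})$.
Lemma~\ref{lm:class}(i) and \eqref{eq:comp} give $Aa \le 0$ entrywise,
so $\Lambda(M)\langle a^0,a\rangle=\langle a^0,Aa\rangle \le 0$.
If $\Lambda(M)=0$, then $Aa=0$.
Therefore equality holds in \eqref{eq:comp} for every $w$, and $x_w$ has the sign of $k_{v(w)} \neq 0$.
Moreover, $l_w=\pm l_{\bar w} \circ \iota_*$ yields
$x_w=\pm a_{v(\bar w)}/b_w$ and $x_{\bar w}=\pm a_{v(w)}/b_w$ with the same choice of sign.
Thus adjacent pieces have charges of the same sign.
\end{proof}

\section{Weighted curvature on collars}\label{sc:collar}

Throughout this section, a dot denotes the derivative in the arclength $s$ of a geodesic,
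and a prime denotes the derivative in the collar coordinate $t$.

\subsection{Weighted curvature}

We shall use \eqref{eq:Kpsi} in the following form.
If $\sigma>0$ and $\zeta:=\sigma^{-1/2}$, then the substitution $u=\zeta\eta$ changes the Lagrangian
$\dot\eta^2/\sigma$ into $\dot u^2-Ku^2$, up to a total derivative, where $K:=-\ddot\zeta/\zeta$.

\begin{lemma}[Weighted index identity]\label{lm:weight}
Let $\sigma,\zeta,K$ be as above, and let $S$ be a nowhere vanishing smooth function.
Define a weight $\psi$ by $\dot\psi=\dot\zeta/\zeta+\sigma/S$.
Then $K_\psi=\sigma(\sigma-\dot S)/S^2$, and every smooth function $\eta$ satisfies
\[ \frac{\dot\eta^2}{\sigma}-\frac{\td}{\td s}\bigg(\frac{\eta^2}{S}\bigg)
 =\frac{1}{\sigma}\bigg(\dot\eta-\frac{\sigma}{S}\eta\bigg)^2-K_\psi\frac{\eta^2}{\sigma}. \]
\end{lemma}

\begin{proof}
We have
\[ \ddot\psi+\dot\psi^2=\frac{\ddot\zeta}{\zeta}
 +\frac{1}{S}\bigg(\dot\sigma+2\sigma\frac{\dot\zeta}{\zeta}\bigg)+\frac{\sigma(\sigma-\dot S)}{S^2}, \]
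and the middle term vanishes since $\sigma=\zeta^{-2}$.
The second assertion follows by expanding the square.
\end{proof}

\subsection{Admissible collars}

Let $T$ be the quotient of a two-dimensional vector space $E$ by a lattice.
A \emph{collar datum} consists of a basis $f_-,f_+$ of $E$
and covectors $l_-,l_+ \in E^*$ with $l_\pm(f_\pm)=1$.
We put $p_\pm:=l_\pm(f_\mp)$, and call the datum \emph{strict} if $|p_-|<1$ and $|p_+|<1$.
Define $e_\pm \in E^*$ by $e_\pm(f_\pm)=0$ and $e_\pm(f_\mp)=1$.
For $\xi \in E^*$, put
\[ \alpha_\pm(\xi):=\xi(f_\pm), \qquad n_\pm:=\alpha_\mp-p_\pm\alpha_\pm, \]
so that $\xi=\alpha_\pm(\xi)\,l_\pm+n_\pm(\xi)\,e_\pm$.

Let $Q_t$, $t \in [t_-,t_+]$, be a smooth family of positive-definite quadratic forms on $E^*$,
with dual forms $G_t$ on $E$.
We equip $[t_-,t_+] \times T$ with the metric $\td t^2+G_t$.
For fixed $\xi \in E^*$, consider the functions of $t$
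\[ U:=Q_t(\xi), \qquad q_\pm:=Q_t(\xi,e_\pm), \qquad m_\pm:=Q_t(e_\pm), \]
\begin{equation}\label{eq:P}
P_\pm:=4q_\pm q'_\pm U'-2q_\pm^2U''-m_\pm(U')^2.
\end{equation}

\begin{definition}[Admissible collars]\label{df:adm}
The family $Q_t$ is \emph{admissible} if the following conditions hold for all $\xi$.
\begin{enumerate}[(1)]
\item (\emph{Cusp ends}) Near $t_\pm$ we have $Q_t=\alpha_\pm^2+c_\pm\e^{\mp2t}n_\pm^2$
for constants $c_\pm>0$.
\item (\emph{Unimodality}) If $U'(t)>0$, then $U'>0$ on $[t_-,t]$.
If $U'(t)<0$, then $U'<0$ on $[t,t_+]$.
\item (\emph{Weighted curvature}) Where $U'>0$, we have $q_- \ne 0$ and $P_- \ge 0$.
Where $U'<0$, we have $q_+ \neq 0$ and $P_+ \ge 0$.
\end{enumerate}
\end{definition}

The definition is invariant under reversing $t$ and exchanging the two ends.
Condition (1) means $G_t=l_\pm^2+c_\pm^{-1}\e^{\pm2t}e_\pm^2$,
which is the metric of a cusp modelled on $\HH^2 \times \R$.

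Along a unit speed geodesic $\gamma(s)=(t(s),z(s))$, the \emph{momentum} $\xi:=G_t\dot z$ is constant, and
\begin{equation}\label{eq:geod}
\dot z=Q_t\xi, \qquad \dot t^2+U=1, \qquad \ddot t=-U'/2.
\end{equation}
We denote the index form by
$I(V):=\int \big(|\nabla_{\dot\gamma}V|^2-\langle R(V,\dot\gamma)\dot\gamma,V\rangle\big)\,\td s$.

\begin{proposition}[Index inequality]\label{pr:index}
Let $\gamma:[s_0,s_1] \to [t_-,t_+] \times T$ be a unit speed geodesic in an admissible collar,
whose momentum satisfies $\max_t Q_t(\xi) \neq 1$.
Let $V$ be a smooth vector field along $\gamma$.
Suppose that, at each endpoint, either $V$ vanishes or $\gamma$ meets the boundary transversally.
Then $I(V) \ge 0$.
\end{proposition}

\begin{proof}
Write $V=(\tau,Z)$ with $Z(s) \in E$, and consider the variation $(t+r\tau,z+rZ)$.
The second derivative of its energy at $r=0$ is $\int \mathcal L\,\td s$, where
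\begin{align*}
\mathcal L&=\dot\tau^2+G(\dot Z,\dot Z)+2\tau G'(\dot z,\dot Z)+\frac{\tau^2}{2}G''(\dot z,\dot z)\\
&=\dot\tau^2-\frac{U''}{2}\tau^2+|\dot Z-\tau Q'\xi|_G^2.
\end{align*}
Here we used $G'=-GQ'G$ and $G''=-GQ''G+2GQ'GQ'G$.
By the second variation formula,
\begin{equation}\label{eq:second}
I(V)=\int_{s_0}^{s_1}\mathcal L\,\td s-[\Phi_0]_{s_0}^{s_1}, \qquad
\Phi_0:=\tau G'(Z,\dot z)-\frac{\dot t}{2}G'(Z,Z).
\end{equation}
Where $\dot t \neq 0$, put $W:=\dot\tau-\ddot t\tau/\dot t$ and $\Phi_1:=\ddot t\tau^2/\dot t$.
Since $\dddot t=-U''\dot t/2$, we find
\begin{equation}\label{eq:L}
\mathcal L=\dot\Phi_1+W^2+|\dot Z-\tau Q'\xi|_G^2.
\end{equation}
Put $x:=e_-(Z)$.
Near $t_-$, with $\rho:=c_-\e^{2t}$ and $n:=n_-(\xi)$, we have
\begin{equation}\label{eq:cusp}
q_-=\rho n, \qquad \ddot t=-\rho n^2, \qquad \Phi_0=-2n\tau x+\frac{\dot t}{\rho}x^2.
\end{equation}

We first assume $\max_t U<1$.
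Then $\dot t$ never vanishes, and \eqref{eq:second} and \eqref{eq:L} give
$I(V) \ge [\Phi_1-\Phi_0]_{s_0}^{s_1}$.
By \eqref{eq:cusp}, at $t_-$ we have
\[ \Phi_0-\Phi_1=\frac{(\dot tx-\rho n\tau)^2}{\rho\dot t}. \]
This is nonnegative if $\gamma$ enters the collar, and nonpositive if it leaves.
The same holds at $t_+$ by symmetry, and $\Phi_0=\Phi_1=0$ where $V=0$.
Hence $I(V) \ge 0$.

Next we assume $\max_t U>1$.
Then $\gamma$ stays on one side of a maximum point of $U$, say on the side of $t_-$.
By the mean value theorem and unimodality, $U'>0$ along $\gamma$.
Thus $\ddot t<0$, so $\dot t$ has at most one zero.
We drop the subscript from $e_-,q_-,m_-,P_-$.
Along $\gamma$ we have $q \neq 0$ and $P \ge 0$.

Where $\dot t \neq 0$, put
\[ \eta:=x-\frac{q\tau}{\dot t}, \qquad \sigma:=m+\frac{q^2}{\dot t^2}, \qquad S:=\frac{2q^2}{U'\dot t}. \]
Since $\dot q=\dot t\,e(Q'\xi)$, we have $\dot\eta=e(\dot Z-\tau Q'\xi)-qW/\dot t$.
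The Cauchy--Schwarz inequality and \eqref{eq:L} therefore give
$\mathcal L \ge \dot\Phi_1+\dot\eta^2/\sigma$.
Moreover, by \eqref{eq:geod},
\[ \dot S-\sigma=\bigg(\frac{2q^2}{U'}\bigg)'-m=\frac{P}{(U')^2}. \]
Hence the weight of Lemma~\ref{lm:weight} has the weighted curvature
\begin{equation}\label{eq:KP}
K_\psi=-\frac{m\dot t^2+q^2}{4q^4}\,P \le 0,
\end{equation}
and that lemma yields $\mathcal L \ge \dot\Phi$ for
\[ \Phi:=\Phi_1+\frac{\eta^2}{S}=\frac{\ddot t}{q^2}\,(2q\tau x-\dot tx^2). \]
The last expression is smooth on all of $[s_0,s_1]$,
so $\mathcal L \ge \dot\Phi$ also holds at a zero of $\dot t$.
By \eqref{eq:cusp}, we have $\Phi=\Phi_0$ at $t_-$.
Therefore $I(V) \ge [\Phi-\Phi_0]_{s_0}^{s_1}=0$.
\end{proof}

\subsection{Construction of admissible collars}

\begin{proposition}[Existence of collars]\label{pr:collar}
Every strict collar datum has an admissible family $Q_t$.
If a linear involution of $E$ exchanges $(f_-,l_-)$ and $(f_+,l_+)$ up to sign,
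then the family can be chosen so that the involution takes $Q_t$ to $Q_{t_-+t_+-t}$.
\end{proposition}

We stress that no relation between $p_-$ and $p_+$ is assumed.
For the cusps to be joined along a flat totally geodesic torus,
as in nonpositive curvature, one would need $p_-=p_+$.

\begin{proof}
The family will follow three line segments in the space of quadratic forms,
from $\alpha_-^2$ toward $\alpha_+^2$, with the two corners rounded off.

\emph{Step 1: The middle segment.}
Put $Q^\pm:=\alpha_\pm^2+\nu n_\pm^2$.
Since the datum is strict, we can fix $\nu>0$ so small that
\[ Q^\mp(l_\pm)=p_\pm^2+\nu(1-p_-p_+)^2<1=Q^\pm(l_\pm). \]
Thus $Q^\pm$ are positive-definite and $Q^+-Q^-$ is indefinite.
By simultaneous diagonalization, there are linear coordinates $X,Y$ on $E^*$
and numbers $0<\lambda_-<\lambda_+<1$ such that
\[ Q^\pm=(1-\lambda_\pm)X^2+\lambda_\pm Y^2. \]
Indeed, if $0<\mu_1<1<\mu_2$ are the eigenvalues of $Q^+$ relative to $Q^-$,
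then we take $\lambda_-=(1-\mu_1)/(\mu_2-\mu_1)$ and $\lambda_+=\mu_2\lambda_-$.
The form $D:=Y^2-X^2$ satisfies $D(l_-)<0<D(l_+)$.

From $Q^-(l_-,e_-)=0$ we obtain
\[ (1-\lambda_-)|X(l_-)X(e_-)|=\lambda_-|Y(l_-)Y(e_-)|. \]
Since $|X(l_-)|>|Y(l_-)|$ and $e_- \ne 0$, it follows that
\begin{equation}\label{eq:slope}
\lambda|Y(e_-)|>(1-\lambda)|X(e_-)|
\end{equation}
for $\lambda=\lambda_-$.
Hence \eqref{eq:slope} holds for $\lambda$ in a neighborhood $\mathcal I \subset (0,1)$
of $[\lambda_-,\lambda_+]$.
In the same way, the reverse strict inequality holds for $e_+$ on $\mathcal I$,
after shrinking $\mathcal I$.

For $\delta>0$, let $\lambda(t) \in (0,1)$ solve $\lambda'=\delta\lambda(1-\lambda)$, and put
\[ R_t:=(1-\lambda)X^2+\lambda Y^2=Q^-+(\lambda-\lambda_-)D. \]
We write $P_\pm[R]$ for \eqref{eq:P} computed from this family.
Let $e=e_\pm$, evaluate $X,Y,D$ at $\xi$, and put
$q_1:=(1-\lambda)X\,X(e)$ and $q_2:=\lambda Y\,Y(e)$, so that $q_\pm=q_1+q_2$.
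Using $\lambda''=(\lambda')^2(\lambda^{-1}-(1-\lambda)^{-1})$, we compute
\begin{align*}
P_\pm[R]&=(\lambda')^2D\,\bigg\{\frac{2(q_2^2-q_1^2)}{\lambda(1-\lambda)}-m_\pm D\bigg\}\\
&=\frac{(\lambda')^2D}{\lambda(1-\lambda)}
 \Big\{\lambda^2Y(e)^2(Y^2+U)-(1-\lambda)^2X(e)^2(X^2+U)\Big\}.
\end{align*}
Together with \eqref{eq:slope} and its counterpart, this shows for $\lambda \in \mathcal I$ and $\xi \neq 0$ that
\begin{equation}\label{eq:mid}
\begin{split}
D(\xi) \ge 0 &\ \Longrightarrow\ R_t(\xi,e_-) \neq 0,\ \ P_-[R] \ge 0,\\
D(\xi) \le 0 &\ \Longrightarrow\ R_t(\xi,e_+) \neq 0,\ \ P_+[R] \ge 0.
\end{split}
\end{equation}
Note also that $|P_\pm[R]| \le C|D(\xi)|$ for bounded $\xi$.

The form $n_\pm^2$ vanishes only on $\R l_\pm$.
Thus we can fix $\delta$ so small that both forms
\begin{equation}\label{eq:jump}
2\nu n_-^2-\delta\lambda_-(1-\lambda_-)D, \qquad 2\nu n_+^2+\delta\lambda_+(1-\lambda_+)D
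\end{equation}
are positive-definite.

\emph{Step 2: Rounding the corners.}
We describe the corner at $Q^-$, and write $n:=n_-$.
For small $\kappa>0$, define
\[ \theta(t):=\bigg(1+\exp\Big(\frac{\kappa}{\kappa-t}-\frac{\kappa}{t}\Big)\bigg)^{-1}
 \quad\text{on } (0,\kappa). \]
We extend it by $1$ for $t \le 0$ and by $0$ for $t \ge \kappa$, and put $\bar\theta:=1-\theta$.
Then $\theta$ is smooth and
\begin{equation}\label{eq:theta}
-\theta' \ge \theta\bar\theta/\kappa.
\end{equation}
Put
\[ L_t:=\alpha_-^2+\rho(t)n^2, \qquad
 \rho(t):=\nu\e^{2t}\bigg(1+\int_0^\kappa 2\theta(r)\e^{2r}\,\td r\bigg)^{-1}. \]
A direct computation gives $P_-[L]=4\rho^3n^4 \ge 0$.
We translate $\lambda(t)$ so that $\lambda(t_\kappa)=\lambda_-$,
where $t_\kappa \in [0,\kappa]$ is the least number for which
\[ \int_0^\kappa\bar\theta\lambda'\,\td t=\lambda(\kappa)-\lambda_-. \]
Such a number exists, since the left hand side is the smaller one for $t_\kappa=0$
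and the larger one for $t_\kappa=\kappa$.
Now set $t_-:=-1$ and define
\[ Q_t:=L_t \ \text{ for } t \le 0, \qquad Q'_t:=\theta L'_t+\bar\theta R'_t \ \text{ for } t \ge 0. \]
By the choices of $\rho$ and $t_\kappa$, we have $Q_t=R_t$ for $t \ge \kappa$.
We follow $R_t$ until $\lambda$ is close to $\lambda_+$,
and treat the corner at $Q^+$ by the same rule with the two ends exchanged.

For small $\kappa$, this gives a smooth positive-definite family satisfying (1) of Definition~\ref{df:adm}.
The only choices made are $\nu,\delta,\kappa$, which are common to both ends.
Hence the family has the asserted symmetry.

\emph{Step 3: Unimodality.}
Let $\xi \neq 0$.
Before the second corner we have $U'=2\theta\rho n^2+\bar\theta\lambda'D$.
If $D(\xi) \ge 0$, then $n(\xi) \ne 0$, and $U'>0$ on $[t_-,\kappa)$.
By \eqref{eq:theta}, for small $\kappa$ the ratio $\theta\rho/(\bar\theta\lambda')$
decreases strictly from $\infty$ to $0$ on $(0,\kappa)$.
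Hence, if $D(\xi)<0$ and $n(\xi) \neq 0$, then $U'$ changes sign exactly once on $[t_-,\kappa]$,
from positive to negative.
If $n(\xi)=0$, then $U'=0$ on $[t_-,0]$ and $U'<0$ on $(0,\kappa]$.
Between the corners $U'$ has the sign of $D(\xi)$.
These facts and their counterparts at the other end give (2).

\emph{Step 4: Weighted curvature.}
Condition (3) holds on $[t_-,0]$ because $U' \ge 0$, $q_-=\rho n$ and $P_-[L] \ge 0$ there.
It holds between the corners by \eqref{eq:mid}.
By symmetry, it remains to consider $t \in (0,\kappa)$.

By homogeneity we restrict $\xi$ to the unit circle of a fixed norm.
The positive constants $c,C$ and the $O$-terms below are independent of $\xi$, $t$ and small $\kappa$.
Put $J:=L'-R'$.
As $\kappa \to 0$, it converges uniformly on $[0,\kappa]$ to the first form in \eqref{eq:jump},
so $J(\xi) \ge c$.
Since $\theta$ is monotone, we have
\begin{align}
Q-L&=O(\kappa\bar\theta), & Q'-L'&=O(\bar\theta), & Q''-L''&=\theta'J+O(\bar\theta), \label{eq:QL}\\
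Q-R&=O(\kappa\theta), & Q'-R'&=O(\theta), & Q''-R''&=\theta'J+O(\theta). \label{eq:QR}
\end{align}
By \eqref{eq:theta}, the term $\theta'J$ contributes at least
$c\kappa^{-1}q_\pm^2\theta\bar\theta$ to $P_\pm$.

Suppose $U'>0$.
Since $D(l_-)<0$, we have $D \le Cn^2-c$ on the unit circle.
Hence $2\theta\rho n^2+\bar\theta\lambda'D>0$ implies
\begin{equation}\label{eq:small}
n \neq 0, \qquad \bar\theta \le Cn^2.
\end{equation}
In particular, $q_-=\rho n+O(\kappa\bar\theta)$ satisfies $|q_-| \ge c|n|$.
\begin{itemize}
\item Let $\theta \ge 1/2$.
For the family $L$, we have $q_-,q'_-=O(|n|)$ and $U',U''=O(n^2)$.
Therefore \eqref{eq:QL} and \eqref{eq:small} give
\[ P_- \ge P_-[L]-C\bar\theta n^2+c\kappa^{-1}\bar\theta n^2. \]
\item Let $\theta \le 1/2$.
Then $|n| \ge c$ by \eqref{eq:small}, and $U'>0$ gives $D \ge -C\theta$.
Thus $P_-[R] \ge -C\theta$ by Step 1, and \eqref{eq:QR} gives
$P_- \ge -C\theta+c\kappa^{-1}\theta$.
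\end{itemize}

Suppose $U'<0$.
Then $D(\xi)<0$.
By \eqref{eq:mid} and the compactness of $\{D \le 0\}$ in the unit circle,
we have $|q_+| \ge c$ for small $\kappa$.
\begin{itemize}
\item Let $\theta \le 1/2$.
Then \eqref{eq:mid} and \eqref{eq:QR} give $P_+ \ge -C\theta+c\kappa^{-1}\theta$.
\item Let $\theta \ge 1/2$.
Then $U'<0$ gives $n^2 \le C\bar\theta$.
By \eqref{eq:QL}, we have $U'=O(\bar\theta)$ and $U''=\theta'J(\xi)+O(\bar\theta)$.
Hence $P_+ \ge -C\bar\theta+c\kappa^{-1}\bar\theta$.
\end{itemize}
All four lower bounds are nonnegative when $\kappa$ is small.
This proves (3).
\end{proof}

\section{Conjugate points on graph manifolds}\label{sc:main}

\subsection{Existence theorem}

\begin{theorem}[Existence theorem]\label{th:exist}
Every graph manifold $M$ with $\Lambda(M)<0$ admits a $C^\infty$-Riemannian metric without conjugate points.
\end{theorem}

\begin{proof}
Take strictly compatible classes $l^v$ by Lemma~\ref{lm:spec}(i),
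and the metrics $h_v+\omega_v^2$ given by Lemma~\ref{lm:class}(ii).
Without changing the diffeomorphism type of $M$, we may assume that $\iota$ is affine.
For each pair $\{w,\bar w\}$, consider the collar datum on $E=H_1(T_w;\R)$ given by
\[ f_-:=\frac{f_w}{a_{v(w)}}, \qquad f_+:=\frac{f'_w}{a_{v(\bar w)}}, \qquad
 l_-:=l_w, \qquad l_+:=l_{\bar w} \circ \iota_*. \]
It is strict, so Proposition~\ref{pr:collar} provides an admissible collar.
If $\bar w=w$, we take the symmetric collar and divide it by the free isometric involution
$(t,z) \mapsto (t_-+t_+-t,\iota z)$.

The covector $e_-$ is a constant multiple of $\td y$.
Hence, near $t_-$, the collar metric has the form
\[ \td t^2+l_w^2+\ell_w^2\e^{-2(t-t_-)}\,\td y^2 \]
for some $\ell_w>0$.
This is the metric of the cusp of $M_{v(w)}$ near the horocycle of length $\ell_w$,
provided that $\ell_w$ is small enough.
The same holds at $t_+$.
Multiplying all the classes $l^v$ by one positive constant, and all $G_t$ by its square,
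preserves admissibility and multiplies every $\ell_w$ by that constant.
We may thus assume that all $\ell_w$ are small.
Truncating the cusps and inserting the collars, we obtain a smooth metric on $M$.
It has nonpositive curvature outside the collars.

Call a geodesic \emph{exceptional} if it is somewhere tangent to a boundary torus of a collar,
or passes through the interior of a collar with a momentum satisfying $\max_tQ_t(\xi)=1$.
(In a quotient collar we use its double cover.)
The unit vectors tangent to exceptional geodesics form a null set.
For the first condition, they lie in the flow-out of a three-dimensional submanifold
of the five-dimensional unit tangent bundle.
For the second, $\{\xi \mid \max_tQ_t(\xi)=1\}$ is null in $E^*$ by homogeneity,
and it suffices to test the condition at rational times.

Suppose that there are conjugate points.
Then some geodesic segment has a smooth vector field $V$, vanishing at both ends, with $I(V)<0$.
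This property is open in the initial vector, so we may take the geodesic to be non-exceptional.
The boundary tori of the collars cut the segment into finitely many arcs.
An arc outside the collars contributes nonnegatively to $I(V)$, since the curvature is nonpositive there.
An arc in a collar contributes nonnegatively by Proposition~\ref{pr:index}.
This is a contradiction.
\end{proof}

\subsection{Obstruction theorem}

Let $M$ be a closed manifold with a $C^\infty$-metric without conjugate points,
and let $\Gamma:=\pi_1(M)$ act on the universal cover.
Put $\|g\|:=\min_x d(x,gx)$ for $g \in \Gamma$.
Every $g \ne 1$ has an \emph{axis}, that is, a unit speed geodesic $c$ with $gc(t)=c(t+\|g\|)$.
Since geodesics in the universal cover are minimizing, we have
\begin{equation}\label{eq:stable}
\|g\|=\lim_{j \to \infty}\frac{d(x,g^jx)}{j}
\end{equation}
for every $x$.
Let $Z(g)$ be the centralizer of $g$, and let
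$u_c(x):=\lim_{t \to \infty}\{d(x,c(t))-t\}$ be the Busemann function of $c$.
We use the following result, which is the main step in the virtual splitting theorem for centralizers.

\begin{theorem}[Ivanov--Kapovitch \cite{IK}]\label{th:IK}
Let $c$ be an axis of $g \neq 1$, and let $h \in Z(g)$.
Then $u_c-u_c \circ h$ is constant on the union of the axes of $g$.
\end{theorem}

Denote this constant by $\beta_g(h)$.
The union of the axes is $Z(g)$-invariant, so $\beta_g:Z(g) \to \R$ is a homomorphism.
We have $\beta_g(g)=\|g\|$.
Since $u_c$ is $1$-Lipschitz, \eqref{eq:stable} gives $|\beta_g(h)| \le \|h\|$.
These properties characterize $\beta_g$.

\begin{lemma}\label{lm:unique}
Let $H \subset Z(g)$ be a subgroup containing $g$.
If a homomorphism $l:H \to \R$ satisfies $l(g)=\|g\|$ and $|l(h)| \le \|h\|$ for all $h \in H$,
then $l=\beta_g|_H$.
\end{lemma}

\begin{proof}
Put $x:=c(0)$.
For $h \in H$, as $j \to \infty$ we have
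\[ j\|g\|+l(h) \le \|g^jh\| \le d(h^{-1}x,g^jx)=j\|g\|+u_c(h^{-1}x)+o(1). \]
Since $u_c(x)=0$, we have $u_c(h^{-1}x)=\beta_g(h)$.
Thus $l(h) \le \beta_g(h)$, and replacing $h$ with $h^{-1}$ gives equality.
\end{proof}

\begin{theorem}[Obstruction theorem]\label{th:obst}
If a graph manifold $M$ admits a $C^\infty$-metric without conjugate points,
then $\Lambda(M)<0$ or $M$ is borderline.
\end{theorem}

\begin{proof}
Let $f \in \pi_1(M_v)$ be a regular fibre.
The subgroup $H_v \subset \pi_1(M_v)$ preserving the orientation of the fibres
has index at most two and centralizes $f$.
If $k \in \pi_1(M_v) \setminus H_v$, then $kfk^{-1}=f^{-1}$,
and Lemma~\ref{lm:unique} gives $-\beta_f(khk^{-1})=\beta_f(h)$ on $H_v$.
Therefore $\beta_f|_{H_v}$ defines a class $l^v \in H^1(M_v;\cO_v)$, with $a_v=\|f\|>0$.
The lemma also shows that $\beta_{f^{-1}}=-\beta_f$,
and that $\beta_f$ is natural under conjugation in $\Gamma$.

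Consequently, on the subgroup $\pi_1(T_w) \cong \Z^2$, we have
$l_w=\beta_{f_w}$ and $l_{\bar w} \circ \iota_*=\beta_{f'_w}$.
It follows that $|l_w(f'_w)| \le \|f'_w\|=a_{v(\bar w)}$.
If equality holds, then Lemma~\ref{lm:unique} with $g=f'_w$
gives $l_w=\pm l_{\bar w} \circ \iota_*$.
Thus the classes $l^v$ are compatible, and Lemma~\ref{lm:spec}(ii) applies.
\end{proof}

\subsection{Classification and examples}

\begin{corollary}\label{cr:class}
Let $M$ be a closed connected orientable three-manifold which is not a borderline graph manifold.
Then $M$ admits a $C^\infty$-metric without conjugate points if and only if
it admits a metric of nonpositive curvature or is a graph manifold with $\Lambda(M)<0$.
\end{corollary}

\begin{proof}
The sufficiency follows from Theorem~\ref{th:exist}.
For the necessity, the reduction to graph manifolds is that of \cite{IK}, which we recall.
A manifold without conjugate points is aspherical.
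If $M$ is modelled on $\R^3$ or $\HH^2 \times \R$, or is hyperbolic, then it is nonpositively curved.
If it has a hyperbolic piece in a nontrivial decomposition,
then it has a nonpositively curved metric by \cite{Le}.

In the $\mathrm{Nil}$ and $\widetilde{\mathrm{SL}}_2$ cases,
a finite cover is an oriented circle bundle with nonzero Euler number.
Its fibre $f$ is central and is torsion in homology, contradicting $\beta_f(f)>0$.
In the $\mathrm{Sol}$ case, \eqref{eq:stable} defines a nonzero seminorm on $\Z^2 \otimes \R$
that is invariant under a hyperbolic matrix.
This is impossible, since such a seminorm vanishes on both eigenlines.
The remaining manifolds are graph manifolds, to which Theorem~\ref{th:obst} applies.
\end{proof}

\begin{example}\label{ex:two}
For $i=1,2$, let $M_i:=\Sigma_i \times S^1$, where $\Sigma_i$ is a compact orientable surface
of positive genus with one boundary circle $c_i$, and let $f_i$ be the fibre.
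For $j \in \Z \setminus \{0\}$, glue the pieces by
\[ f_2=c_1, \qquad f_1=c_2+jf_2, \]
and call the result $N_j$.
These manifolds belong to the family considered in \cite{Le}.
Every cohomology class on $M_i$ vanishes on $c_i$, so $k_1=0$, $|k_2|=|j|$ and $|b_w|=1$.
Hence
\[ A=\begin{pmatrix} 0 & -1\\ -1 & |j| \end{pmatrix}, \qquad \Lambda(N_j)<0. \]
\end{example}

\begin{corollary}\label{cr:all}
For all $n \ge 3$ and $j \neq 0$, the closed manifold $N_j \times T^{n-3}$
admits a metric without conjugate points, but no metric of nonpositive sectional curvature.
Its fundamental group has no proper cocompact isometric action on a $\mathrm{CAT}(0)$-space.
\end{corollary}

\begin{proof}
The product of the metric in Theorem~\ref{th:exist} with a flat metric has no conjugate points.
The second assertion follows from the last one, for which we recall the standard argument.

Suppose that such an action exists.
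By the flat torus theorem, translation lengths on the group $\Z^2$ generated by $f_1,f_2$
come from an inner product.
The translation along the axes of $f_i$ is a homomorphism on $Z(f_i)$,
which restricts to $\langle f_i,\cdot\rangle/|f_i|$ on this group (see \cite[II.6.8, II.7.1]{BH}).
Since $c_i$ is a product of commutators in $Z(f_i)$, we have $\langle f_i,c_i\rangle=0$.
Therefore
\[ 0=\langle f_1,c_1\rangle=\langle c_2+jf_2,f_2\rangle=j|f_2|^2, \]
a contradiction.
\end{proof}

\begin{remark}\label{rm:border}
The borderline family contains the mapping torus of a Dehn twist along an essential separating curve.
On a borderline manifold, compatible classes satisfy equality in \eqref{eq:comp}.
Then $D(l_\pm)=0$ in the proof of Proposition~\ref{pr:collar}, and the rounding of the corners breaks down.
We do not know whether these manifolds admit metrics without conjugate points.

The conclusion of Theorem~\ref{th:obst} has the same form as Neumann's criterion \cite{Ne}
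for the existence of an immersed $\pi_1$-injective closed surface of negative Euler characteristic.
It would be interesting to know whether the two properties are equivalent for all graph manifolds.
\end{remark}

{\small
\begin{thebibliography}{AFW}

\bibitem[AFW]{AFW}
M.~Aschenbrenner, S.~Friedl and H.~Wilton, 3-manifold groups.
European Mathematical Society, Z\"urich, 2015.

\bibitem[BH]{BH}
M.~R.~Bridson and A.~Haefliger, Metric spaces of non-positive curvature.
Springer, Berlin, 1999.

\bibitem[BI]{BI}
D.~Burago and S.~Ivanov, Riemannian tori without conjugate points are flat.
Geom.\ Funct.\ Anal.\ {\bf 4} (1994), 259--269.

\bibitem[BM]{BM}
K.~Burns and V.~S.~Matveev, Open problems and questions about geodesics.
Ergodic Theory Dynam.\ Systems {\bf 41} (2021), 641--684.

\bibitem[BS]{BS}
S.~V.~Buyalo and P.~V.~Svetlov, Topological and geometric properties of graph-manifolds.
St.\ Petersburg Math.\ J.\ {\bf 16} (2005), 297--340.

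\bibitem[CS]{CS}
C.~B.~Croke and V.~Schroeder, The fundamental group of compact manifolds without conjugate points.
Comment.\ Math.\ Helv.\ {\bf 61} (1986), 161--175.

\bibitem[Do]{Do}
V.~J.~Donnay, Geodesic flow on the two-sphere, I: Positive measure entropy.
Ergodic Theory Dynam.\ Systems {\bf 8} (1988), 531--553.

\bibitem[Gu]{Gu}
R.~Gulliver, On the variety of manifolds without conjugate points.
Trans.\ Amer.\ Math.\ Soc.\ {\bf 210} (1975), 185--201.

\bibitem[Ho]{Ho}
E.~Hopf, Closed surfaces without conjugate points.
Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.\ {\bf 34} (1948), 47--51.

\bibitem[IK]{IK}
S.~Ivanov and V.~Kapovitch, Manifolds without conjugate points and their fundamental groups.
J.\ Differential Geom.\ {\bf 96} (2014), 223--240.

\bibitem[Le]{Le}
B.~Leeb, 3-manifolds with(out) metrics of nonpositive curvature.
Invent.\ Math.\ {\bf 122} (1995), 277--289.

\bibitem[LMO]{LMO}
Y.~Lu, E.~Minguzzi and S.~Ohta,
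Comparison theorems on weighted Finsler manifolds and spacetimes with $\epsilon$-range.
Anal.\ Geom.\ Metr.\ Spaces {\bf 10} (2022), 1--30.

\bibitem[Ne]{Ne}
W.~D.~Neumann, Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds.
Algebr.\ Geom.\ Topol.\ {\bf 1} (2001), 411--426.

\bibitem[Sc]{Sc}
P.~Scott, The geometries of 3-manifolds.
Bull.\ London Math.\ Soc.\ {\bf 15} (1983), 401--487.

\bibitem[Wo]{Wo}
M.~Wojtkowski, Invariant families of cones and Lyapunov exponents.
Ergodic Theory Dynam.\ Systems {\bf 5} (1985), 145--161.

\bibitem[WY]{WY}
W.~Wylie and D.~Yeroshkin, On the geometry of Riemannian manifolds with density.
Preprint (2016), arXiv:1602.08000.

\end{thebibliography}
}

\end{document}
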